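\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{HC}{Hartshorne's Conjecture}
\newtheorem*{BE}{The Buchsbaum--Eisenbud Criterion}

\theoremstyle{definition}
\newtheorem{remk}[thm]{Remark}
\newtheorem{prob}[thm]{Problem}
\newtheorem{example}[thm]{Example}

\def\A{\mathbf{A}}
\def\C{\mathbf{C}}
\def\P{\mathbf{P}}
\def\Q{\mathbf{Q}}
\def\Oc{\mathbf{O}}
\def\O{\mathcal{O}}
\def\E{\mathcal{E}}
\def\K{\mathcal{K}}
\def\hQ{\widehat{Q}}
\def\hS{\widehat{S}}
\def\<{\langle}
\def\>{\rangle}

\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title[Local complete intersections of small codimension]{The spinor tenfold, Frobenius maps to quadrics, and local complete intersections of small codimension}
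\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every positive characteristic, we construct a normal ninefold in $\P^{13}$ that is a local complete intersection and is arithmetically Gorenstein, but is not a complete intersection, even set-theoretically. Since $9 > \frac{2}{3}\cdot 13$, Hartshorne's conjecture on varieties of small codimension is false for local complete intersections in characteristic $p$. The ninefold is pulled back from the spinor tenfold, which has codimension four in a smooth quadric, along a map built from a power of Frobenius. The same method gives ten-dimensional isolated Gorenstein singularities of codimension four that are not complete intersections. The projective examples are singular, so they do not decide the conjecture for smooth varieties.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A subvariety $X \subset \P^n$ of codimension $c$ is a complete intersection if its homogeneous ideal is generated by $c$ forms. It is a local complete intersection if its ideal sheaf is generated by $c$ functions near each point, as happens whenever $X$ is smooth. In 1974, Hartshorne proposed the following statement, over an algebraically closed field of any characteristic \cite{Hartshorne74}.

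\begin{HC}
A smooth subvariety of $\P^n$ of dimension greater than $\frac{2}{3}n$ is a complete intersection.
\end{HC}

The Grassmannian $G(2,5) \subset \P^9$ and the spinor tenfold $S \subset \P^{15}$ have dimension exactly $\frac23 n$ and are not complete intersections, so the inequality cannot be relaxed. In codimension two, the conjecture predicts that vector bundles of rank two on $\P^n$ split for $n \geq 7$. Payne cites this prediction, in his study of toric vector bundles and the resolution property \cite{Payne09}, as a measure of how little is understood about vector bundles without a torus action; for toric bundles the splitting is a theorem \cite{Kaneyama88, Stapleton20}. Benoist and Voisin have since related the conjecture to the smoothing of algebraic cycles \cite{BenoistVoisin24}.

The evidence for the conjecture includes Barth's theorem on cohomology \cite{Barth70}, Zak's theorem on linear normality \cite{Zak93}, and the case where the dimension is large compared to the degree and codimension \cite{ESS21}. Some of the known criteria, such as those of Faltings \cite{Faltings81} and Ran \cite{Ran83}, use smoothness only through the local complete intersection property. It is therefore natural to expect that this property alone should force $X$ to be a complete intersection in Hartshorne's range. We show that it does not.

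\begin{thm} \label{main}
Let $k$ be an algebraically closed field of characteristic $p > 0$. There is a normal variety $X \subset \P^{13}_k$ of dimension nine with the following properties.
\begin{enumerate}
\item $X$ is a local complete intersection.
\item The homogeneous coordinate ring of $X$ is Gorenstein, and the homogeneous ideal of $X$ has nine minimal generators.
\item $X$ is not the set-theoretic intersection of four hypersurfaces.
\end{enumerate}
\end{thm}

Hartshorne also considered a local form of his conjecture, in which the cone over a smooth variety is replaced by an arbitrary isolated singularity \cite[Section~5]{Hartshorne74}. For a quotient of dimension $r$ of a regular local ring of dimension $n$, the range above becomes $r > \frac13(2n+1)$. In this setting our construction does give isolated singularities, and they are Gorenstein.

\begin{thm} \label{local}
Let $k$ be as above, and let $R$ be the local ring of $\A^{14}_k$ at the origin. There is a prime ideal $\mathfrak p \subset R$ of height four, with nine minimal generators, such that $R/\mathfrak p$ is Gorenstein and has an isolated singularity.
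\end{thm}

\noindent Both theorems are proved in Section~\ref{examples}. The varieties that we construct for Theorem~\ref{main} are singular (Remark~\ref{singular}), so we fall short of a counterexample to the conjecture as displayed above. Our construction requires positive characteristic, and it says nothing about codimension two or about the resolution property.

\vspace{5 pt}

The preimage of the spinor tenfold under a general map $\P^n \rightarrow \P^{15}$ has codimension five. However, $S$ lies on a \emph{smooth} quadric $Q \subset \P^{15}$, and inside $Q$ it is cut out locally by four equations. So a map from $\P^{13}$ that lands in $Q$ produces a local complete intersection of codimension four, one less than expected, and this is enough to cross Hartshorne's bound. The proof has two parts.
\begin{enumerate}
\item Resolve the ideal of $S$ over the coordinate ring of $Q$. Although this ring is singular, the resolution is finite, and it stays exact after pulling back.
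\item Construct a weighted homogeneous map from $\A^{14}$ to the cone over $Q$ that sends only the origin to the vertex, and put it in sufficiently general position.
\end{enumerate}
The first part is independent of the characteristic. The spinor tenfold and its ten quadrics are classical \cite{Mukai95, Zak93}, and the resolution has the self-dual shape familiar from the theory of Gorenstein ideals of codimension four \cite{Reid15}. The second part rests on the identity $(\sum a_i b_i)^q = \sum a_i^q b_i^q$, for $q$ a power of $p$. The idea of using this identity to pass between quadrics and projective spaces is not new. It underlies Tango's rank two bundle on $\P^5$ in characteristic two \cite{Tango76}, and the bundles of small rank on $\P^4$ and $\P^5$ found by Mohan Kumar, Peterson, and Rao \cite{KPR02}, following \cite{Kumar97}. These are the closest precedents that we know. Our contribution is to apply the identity to the spinor tenfold, and to control the ideal, the cohomology, and the singularities of the result.

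The following example shows the gain of one in codimension in its simplest form.

\begin{example}[A plane on the four-dimensional quadric]
Consider the quadric cone $uv = a_1b_1 + a_2b_2$ in $\A^6$, and the linear subspace $L$ given by $u = a_1 = a_2 = 0$. The ideal of $L$ in the cone needs three generators at the vertex, but only two at every other point. Let $q$ be a power of $p$, let $s = z_1z_2 + z_3z_4$, and map $\A^4$ to the cone by
\[
(a_1,b_1,a_2,b_2,u,v) = (z_1^q,\ z_2^q,\ z_3^q,\ z_4^q,\ s,\ s^{q-1}).
\]
Only the origin goes to the vertex. The preimage of $L$ is given by the three forms $s$, $z_1^q$, and $z_3^q$, which therefore define a subscheme of $\P^3$ that is cut out locally by two equations. It is the divisor $q\Lambda$ on the quadric surface $s = 0$, where $\Lambda$ is the line $z_1 = z_3 = 0$.
\end{example}

\section{The spinor tenfold as a subvariety of a quadric} \label{spinor}

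In this section, $k$ is an algebraically closed field of arbitrary characteristic. We describe the spinor tenfold by octonionic equations, from which everything that we need can be checked directly. The results used later are Propositions~\ref{smooth} and \ref{pullback} and Lemma~\ref{projection}.

\subsection{Split octonions}

Let $\Oc$ be the split octonion algebra over $k$. Its elements are Zorn matrices, with scalars on the diagonal and vectors in $k^3$ off the diagonal, multiplied by the rule
\[
\begin{pmatrix} \alpha & e \\ f & \gamma \end{pmatrix}
\begin{pmatrix} \alpha' & e' \\ f' & \gamma' \end{pmatrix}
=
\begin{pmatrix} \alpha\alpha' + e \cdot f' & \alpha e' + \gamma' e - f \times f' \\ \alpha' f + \gamma f' + e \times e' & \gamma\gamma' + f \cdot e' \end{pmatrix}.
\]
The norm is $N = \alpha\gamma - e \cdot f$, and its polar form $\<a,b\> = N(a+b) - N(a) - N(b)$ is nondegenerate. Conjugation $a \mapsto \bar a$ exchanges $\alpha$ with $\gamma$ and changes the signs of $e$ and $f$. It preserves $N$ and reverses products. We use the following standard identities \cite[Chapter~1]{SV00}.
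\begin{gather}
N(ab) = N(a)N(b), \label{norm} \\
\bar a (ab) = N(a)\, b = (ba) \bar a, \label{cancel} \\
\<ab, c\> = \<b, \bar a c\> = \<a, c \bar b\>. \label{adjoint}
\end{gather}
Polarizing (\ref{cancel}) gives
\begin{equation} \label{polar}
\bar a (cb) + \bar c (ab) = \<a,c\>\, b = (ba) \bar c + (bc) \bar a.
\end{equation}
These are polynomial identities, so they hold with coefficients in any commutative $k$-algebra.

Let $C \subset \Oc$ be the set of nonzero elements of norm zero. It is a smooth irreducible variety of dimension seven.

\begin{lem} \label{kernels}
For $x \in C$, the kernel of left multiplication by $x$ is $\bar x \Oc$, and the kernel of right multiplication by $x$ is $\Oc \bar x$. Both have dimension four, and $N$ vanishes on both.
\end{lem}

\begin{proof}
By (\ref{cancel}), $x(\bar x b) = 0$ for all $b$. Conversely, suppose $xy = 0$, and choose $c$ with $\<x,c\> = 1$. Then $y = \bar x (cy)$, by (\ref{polar}). Hence the kernel is $\bar x \Oc$, and $\dim x\Oc + \dim \bar x \Oc = 8$. By (\ref{norm}), $N$ vanishes on $x\Oc$ and $\bar x \Oc$, so each has dimension at most four, and thus exactly four. The statements for right multiplication follow by conjugation.
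\end{proof}

\subsection{The tenfold and the quadric}

Let $W = \Oc \oplus \Oc$, with the nondegenerate quadratic form
\[
\Phi(x,y) = N(x) - N(y).
\]
Let $A = k[W]/(\Phi)$ and $\hQ = \Spec A$. This is the cone over a smooth quadric $Q \subset \P^{15}$. We write $\nu$ for the common image of $N(x)$ and $N(y)$ in $A$.

\begin{defn}
The ideal $I \subset A$ is generated by $\nu$ and the eight coordinates of the product $xy$. We write $\hS = \Spec A/I$.
\end{defn}

\noindent As a subscheme of $W$, the cone $\hS$ is given by the ten quadratic equations $N(x) = N(y) = 0$ and $xy = 0$. Its projectivization $S$ is the spinor tenfold, though we do not need this identification.

\begin{prop} \label{smooth}
The scheme $\hS \smallsetminus \{0\}$ is smooth and irreducible of dimension eleven. In particular, $I$ is locally generated by four elements on $\hQ \smallsetminus \{0\}$.
\end{prop}

\begin{proof}
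By Lemma~\ref{kernels}, left multiplication by $x$ has constant rank on the reduced scheme $C$. So the equations $xy = 0$ define a subbundle of rank four in $C \times \Oc$. Its total space is reduced, and $N(y)$ vanishes on it. Therefore the open subscheme of $\hS$ where $x \neq 0$ is a vector bundle of rank four over $C$. The same holds where $y \neq 0$. These two open sets meet, and they cover $\hS \smallsetminus \{0\}$, which proves the first statement. The second follows because $\hQ \smallsetminus \{0\}$ is smooth of dimension fifteen.
\end{proof}

\subsection{A finite free resolution}

Let $E = k \oplus \Oc$, and let $\varepsilon: A \rightarrow A \otimes E$ take $1$ to $(\nu, xy)$. Define $\delta : A \otimes E \rightarrow A \otimes W$ by
\[
\delta(t,z) = (tx - z \bar y, \ ty - \bar x z).
\]
Identifying $W$ with its dual by the polar form of $\Phi$, we get a sequence of free modules of ranks $1, 9, 16, 9, 1$,
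\[
F_\bullet : \quad 0 \rightarrow A \xrightarrow{\ \varepsilon\ } A \otimes E \xrightarrow{\ \delta\ } A \otimes W \xrightarrow{\ \delta^*} A \otimes E^* \xrightarrow{\ \varepsilon^*} A.
\]
The image of $\varepsilon^*$ is $I$.

\begin{lem} \label{ranks}
The sequence $F_\bullet$ is a complex. At each closed point of $\hQ \smallsetminus \hS$, its maps have ranks $1$, $8$, $8$, and $1$.
\end{lem}

\begin{proof}
By (\ref{cancel}), $\delta \varepsilon = 0$, and hence $\varepsilon^* \delta^* = 0$. By (\ref{adjoint}), both $\<x, z \bar y\>$ and $\<y, \bar x z\>$ are equal to $\<xy, z\>$. Together with (\ref{norm}), this gives
\[
\Phi(\delta(t,z)) = \bigl(t^2 - N(z)\bigr)\bigl(N(x) - N(y)\bigr) = 0.
\]
So the polar form vanishes on the image of $\delta$, which means that $\delta^* \delta = 0$.

Now fix a closed point $(x,y)$ of $\hQ \smallsetminus \hS$, so that $(\nu, xy) \neq 0$. It suffices to show that this vector spans the kernel of $\delta$. Let $(t,z)$ be in the kernel. Multiplying $ty = \bar x z$ on the left by $x$ gives
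\[
t \, (xy) = \nu z.
\]
If $\nu \neq 0$, then $(t,z) = (t/\nu)(\nu, xy)$, as required.

Suppose $\nu = 0$. Then $xy \neq 0$, so $t = 0$, and therefore $\bar x z = 0$ and $z \bar y = 0$. Conjugating the last equation gives $y \bar z = 0$. Choose $w$ with $\<xy, w\> = 1$, and let $c = w \bar y$. By (\ref{adjoint}), $\<x,c\> = 1$. The two halves of (\ref{polar}) give
\[
z = x(\bar c z) + c (\bar x z) = x (\bar c z)
\quad \mbox{and} \quad
\bar c z = (y \bar w) z = \<w,z\>\, y - (y \bar z) w = \<w,z\>\, y.
\]
Hence $z = \<w,z\>\, xy$, and the lemma follows.
\end{proof}

We recall the exactness criterion from \cite{BE73}.

\begin{BE}
Let $0 \rightarrow G_m \rightarrow \cdots \rightarrow G_0$ be a complex of finite free modules over a noetherian ring, and let $r_i = \sum_{j \geq i} (-1)^{j-i} \rank G_j$. The complex is exact in positive degrees if, for each $i \geq 1$, the ideal of $r_i \times r_i$ minors of $G_i \rightarrow G_{i-1}$ has grade at least $i$.
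\end{BE}

\begin{prop} \label{pullback}
Let $R$ be a regular local ring, and let $A \rightarrow R$ be a ring homomorphism that takes the sixteen coordinates into the maximal ideal. Suppose $IR$ has height at least four. Then $F_\bullet \otimes_A R$ is the minimal free resolution of $R/IR$. In particular, $IR$ has height four and nine minimal generators, and $R/IR$ is Gorenstein.
\end{prop}

\begin{proof}
For $F_\bullet$, the numbers $r_i$ are $1$, $8$, $8$, and $1$. By Lemma~\ref{ranks} and the Nullstellensatz, each of the corresponding ideals of minors contains a power of $I$. Their extensions to $R$ therefore have grade at least four, and the criterion shows that $F_\bullet \otimes_A R$ resolves $R/IR$. The matrix entries are forms of degree one or two in the coordinates, so the resolution is minimal. Thus $R/IR$ has projective dimension four. Since the height of $IR$ is at most this projective dimension, it is exactly four, and $R/IR$ is Cohen--Macaulay. It is Gorenstein because the last term of the resolution has rank one.
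\end{proof}

\subsection{Levels and a projection} \label{levels}

Name the coordinates on $W$ by
\[
x = \begin{pmatrix} u & b \\ b' & v \end{pmatrix}
\quad \mbox{and} \quad
y = \begin{pmatrix} c_0 & c \\ a & a_0 \end{pmatrix},
\]
where $a$, $b$, $b'$, and $c$ are vectors of length three. Then $N(x) = uv - b \cdot b'$ and $N(y) = a_0c_0 - a \cdot c$, and
\begin{equation} \label{product}
xy = \begin{pmatrix} u c_0 + b \cdot a & u c + a_0 b - b' \times a \\ c_0 b' + v a + b \times c & v a_0 + b' \cdot c \end{pmatrix}.
\end{equation}
We assign a \emph{level} to each coordinate, as follows.
\[
\begin{array}{c|ccccc}
\mbox{coordinates} & u & a_0,\ a & b,\ b' & c_0,\ c & v \\ \hline
\mbox{level} & 0 & 1 & 2 & 3 & 4
\end{array}
\]
The monomials in $N(x)$ and $N(y)$ have total level four. Those in the top row of (\ref{product}) have total level three, and those in the bottom row have total level five. So, for any integers $d$ and $e$, the form $\Phi$ and the generators of $I$ are homogeneous when the coordinates of level $j$ are given degree $d + ej$.

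Group the coordinates as
\[
\lambda = (u, a_0, a) \in k^5, \qquad \beta = (b, b') \in k^6, \qquad \mu = (v, -c_0, c) \in k^5.
\]
With $\Theta(\beta) = b \cdot b'$, we have
\begin{equation} \label{split}
\Phi = \lambda \cdot \mu - \Theta(\beta).
\end{equation}

\begin{lem} \label{projection}
The projection $\lambda : \hS \rightarrow \A^5$ is smooth over $\A^5 \smallsetminus \{0\}$, and its fiber over $0$ has dimension at most eight.
\end{lem}

\begin{proof}
We use the two vector bundle structures from the proof of Proposition~\ref{smooth}.

Where $u \neq 0$, regard $\hS$ as a bundle over $x \in C$. On this part of $C$, the functions $u$, $b$, and $b'$ are coordinates. The top row of (\ref{product}) expresses $(c_0,c)$ in terms of $(a_0,a)$, so $(a_0,a)$ are linear coordinates on the four-dimensional fibers. Thus $\lambda$ is a coordinate projection there.

Where $(a_0,a) \neq 0$, regard $\hS$ as a bundle over $y \in C$, with fiber $\Oc \bar y$. The map $y \mapsto (a_0,a)$ is smooth on this part of $C$, because $N(y)$ is a nonzero linear function of $(c_0,c)$. The top left entry of $\left(\begin{smallmatrix} \alpha & e \\ f & \gamma \end{smallmatrix}\right) \bar y$ is $\alpha a_0 - e \cdot a$, so $u$ is a nonzero linear function on each fiber. Hence $\lambda$ is smooth there as well.

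Finally, suppose $\lambda = 0$. Then $y$ lies in a four-dimensional space, and for each $y \neq 0$, so does $x$. The locus in $\hS$ where $y = 0$ has dimension seven.
\end{proof}

\section{From maps to the quadric to subschemes of $\P^{13}$} \label{maps}

The field $k$ is still of arbitrary characteristic. Let $P$ be the polynomial ring in fourteen variables, with its standard grading.

\subsection{The subscheme associated to an admissible map}

\begin{defn}
A morphism $\psi : \A^{14} \rightarrow \hQ$ is admissible if it takes no point other than the origin to $0$, and there are integers $d > 0$ and $e \geq 0$ such that each coordinate of level $j$ pulls back to a form of degree $d + ej$.
\end{defn}

\noindent An admissible map is finite, by the graded Nakayama lemma. By Section~\ref{levels}, the ideal $IP$ is homogeneous. We write $X_\psi \subset \P^{13}$ for the subscheme that it defines.

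\begin{prop} \label{ninefold}
Suppose $\psi$ is admissible and $\dim X_\psi \leq 9$. Then $X_\psi$ is a connected local complete intersection of pure dimension nine. Its homogeneous ideal is $IP$, which has nine minimal generators, and $P/IP$ is Gorenstein.
\end{prop}

\begin{proof}
Apply Proposition~\ref{pullback} to the localization of $P$ at the origin. Since $P/IP$ is graded, it follows that $P/IP$ is Gorenstein of dimension ten, and that $IP$ has nine minimal generators. As $P/IP$ is Cohen--Macaulay of dimension at least two, $IP$ is saturated and $X_\psi$ is connected and equidimensional. Finally, $\psi$ maps $\A^{14} \smallsetminus \{0\}$ into $\hQ \smallsetminus \{0\}$, where $I$ is locally generated by four elements, by Proposition~\ref{smooth}.
\end{proof}

\subsection{An extra cohomology class}

For an admissible map $\psi$, let $X_1$ and $X_2$ be the subschemes of $\P^{13}$ given by $x \circ \psi = 0$ and $y \circ \psi = 0$, respectively. Each is defined by eight forms, so each is nonempty, with all components of dimension at least five. They are disjoint because $\psi$ is admissible. Both lie in $X_\psi$, since $\nu = N(x) = N(y)$. The presence of two disjoint subschemes of more than half the dimension has the following consequence.

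\begin{prop} \label{not stci}
Suppose $\psi$ is admissible, $\dim X_\psi \leq 9$, and $\dim X_2 = 5$. Then $X_\psi$ is not the set-theoretic intersection of four hypersurfaces.
\end{prop}

\begin{proof}
Write $X = X_\psi$. Left multiplication by $x \circ \psi$ is a homogeneous $8 \times 8$ matrix, so it gives a map between sums of line bundles on $X$. On $X \smallsetminus X_1$, this map is locally pulled back from $C$, so its kernel $\K$ is a subbundle of rank four. The vector $y \circ \psi$ is a section of $\K$ with zero scheme $X_2$. Since $X$ is Cohen--Macaulay and $X_2$ has codimension four, $X_2$ is regularly embedded in $X$. Because $X$ is projective, $\O_{X_2}$ has a finite resolution $\E_\bullet$ by vector bundles on $X$.

Fix a prime $\ell$ that is invertible in $k$, and ignore Tate twists. Let $h$ be the hyperplane class, and let
\[
\alpha = \sum_i (-1)^i \ch_4(\E_i) \ \in H^8(X, \Q_\ell).
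\]
By Riemann--Roch for regular embeddings \cite[Section~18.1]{Fulton98}, the cap product of this class with $[X]$ is $[X_2]$. So $\alpha h^5$ has degree $\deg X_2 > 0$ on $X$, and $\alpha \neq 0$. On the other hand, $\E_\bullet$ is exact away from $X_2$, so $\alpha$ restricts to zero on $X_1$. Since $\dim X_1 \geq 5$, the class $h^4$ does not restrict to zero on $X_1$. Therefore $\alpha$ is not a multiple of $h^4$.

Suppose now that $X$ is cut out as a set by four forms, so that $U = \P^{13} \smallsetminus X$ is a union of four affine open sets. An affine variety has no \'etale cohomology above its dimension \cite[VI.7]{Milne80}, so $H^i(U, \Q_\ell) = 0$ for $i > 13 + 3$. By Poincar\'e duality \cite[VI.11]{Milne80}, $H^9_c(U, \Q_\ell)$ is dual to $H^{17}(U, \Q_\ell)$, and hence is zero. So $H^8(\P^{13}, \Q_\ell)$ surjects onto $H^8(X, \Q_\ell)$, which contradicts the previous paragraph.
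\end{proof}

Nothing so far has used the characteristic, and this raises a concrete question over the complex numbers.

\begin{prob} \label{problem}
Is there a nonconstant morphism from $\P^{13}_\C$ to the smooth quadric of dimension fourteen?
\end{prob}

\noindent Such a morphism is an admissible map with $e = 0$. After composing with a general element of $\SO(\Phi)$, the preimage of $S$ would be smooth of dimension nine, by Kleiman's transversality theorem \cite{Kleiman74}. By Proposition~\ref{ninefold}, a positive answer would therefore disprove Hartshorne's conjecture over $\C$. The analogous morphism from $\P^3_\C$ to the four-dimensional quadric does exist, by the identity
\[
z_1^2z_2^2 + z_3^2z_4^2 = (z_1z_2 + i z_3z_4)(z_1z_2 - i z_3z_4).
\]

\section{Local complete intersections in Hartshorne's range} \label{examples}

From now on, $k$ is algebraically closed of characteristic $p > 0$, and $q \geq 3$ is a power of $p$.

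\subsection{A Frobenius map to the quadric}

Write $\Phi = uv - G$, where
\[
G = b \cdot b' + a_0 c_0 - a \cdot c
\]
is a quadratic form in the fourteen coordinates of levels one, two, and three. Index the variables $z_w$ of $P$ by these coordinates $w$. If $w$ has level $j$, set
\[
m_w = 4 + (q-2) j.
\]
Let $s \in P$ be obtained from $G$ by substituting $z_w^{m_w}$ for each $w$. The monomials of $G$ have total level four, so $s$ is homogeneous of degree $4q$.

\begin{prop} \label{frobenius}
The formulas
\[
u = s, \qquad v = s^{q-1}, \qquad w = z_w^{\,q m_w}
\]
define an admissible map $\psi_0 : \A^{14} \rightarrow \hQ$.
\end{prop}

\begin{proof}
The coefficients of $G$ lie in the prime field, so $G$ pulls back to $s^q$, as does $uv$. Hence the image lies in $\hQ$. A power of each variable occurs among the coordinates, so only the origin maps to $0$. A coordinate of level $j$ pulls back to a form of degree $4q + q(q-2)j$. This holds for $w$ by definition, and for $u$ and $v$ because their degrees are $4q$ and $4q(q-1)$.
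\end{proof}

\begin{example}[Explicit equations] \label{explicit}
Substitute the formulas of Proposition~\ref{frobenius} into $a_0c_0 - a \cdot c$ and the eight entries of (\ref{product}). This gives nine forms, with coefficients in the prime field, that define $X_{\psi_0}$. We claim that this scheme has properties (1), (2), and (3) of Theorem~\ref{main}.

The image of $\psi_0$ lies in the hypersurface $v = u^{q-1}$. This hypersurface does not contain $\hS$, since $\hS$ contains the $v$-axis. By Proposition~\ref{smooth}, it meets $\hS$ in dimension at most ten. Since $\psi_0$ is finite, $\dim X_{\psi_0} \leq 9$. The subscheme $X_2$ is defined by powers of eight of the variables, so it has dimension five. The claim now follows from Propositions~\ref{ninefold} and \ref{not stci}.
\end{example}

To obtain a normal variety, we must perturb $\psi_0$. Its differential has rank at most one, and composing with a constant element of $\SO(\Phi)$ does not change that. Instead, we compose with an orthogonal transformation that varies from point to point.

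\subsection{Transversality of general graphs}

The following form of Bertini's theorem holds in every characteristic. We say that a vector space of regular functions on a smooth variety $Y$ \emph{separates first jets} if it surjects onto $\O_{Y,z}/\mathfrak m_z^2$ for each closed point $z$.

\begin{lem} \label{bertini}
Let $Y$ be a smooth variety of dimension $n$, let $\Omega \subset \A^m$ be open, and let $\Sigma \subset Y \times \Omega$ be a smooth closed subscheme of pure codimension $c \leq n$. Let $L_1, \ldots, L_m$ be finite-dimensional spaces of regular functions on $Y$ that separate first jets. Then, for general $f$ in $L = L_1 \times \cdots \times L_m$, the scheme
\[
\{ z \in f^{-1}(\Omega) \ | \ (z, f(z)) \in \Sigma \}
\]
is empty or smooth of pure dimension $n - c$.
\end{lem}

\begin{proof}
Fix a point $\sigma = (z, \xi)$ of $\Sigma$. The $f$ with $f(z) = \xi$ form an affine subspace of codimension $m$ in $L$, and $f \mapsto df_z$ is a surjective affine linear map from this subspace to $\Hom(T_zY, k^m)$. Taking graphs identifies $\Hom(T_zY, k^m)$ with an open subset of the Grassmannian of $n$-planes in $T_zY \oplus k^m$. In this Grassmannian, the planes that are not transverse to $T_\sigma \Sigma$ have codimension $n - c + 1$. Hence the pairs $(\sigma, f)$ such that the graph of $f$ meets $\Sigma$ nontransversally at $\sigma$ form a set of dimension at most
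\[
(n + m - c) + (\dim L - m) - (n - c + 1) = \dim L - 1.
\]
This set does not dominate $L$, so the graph of a general $f$ is transverse to $\Sigma$.
\end{proof}

\subsection{Normal ninefolds}

We use the decomposition (\ref{split}), and write $\<\ ,\ \>_\Theta$ for the polar form of $\Theta$. Let $\A^{40}$ parametrize tuples $\xi = (\eta_1, \ldots, \eta_5, M)$, where each $\eta_i$ is in $k^6$ and $M$ is an alternating $5 \times 5$ matrix. Define a linear automorphism of $W$ by $g_\xi(\lambda, \beta, \mu) = (\lambda, \beta', \mu')$, where
\begin{align*}
\beta' &= \beta + \sum_i \lambda_i \eta_i, \\
\mu'_i &= \mu_i + \<\beta, \eta_i\>_\Theta + \lambda_i \Theta(\eta_i) + \sum_{j > i} \lambda_j \<\eta_i, \eta_j\>_\Theta + \sum_j M_{ij} \lambda_j.
\end{align*}
Then $\lambda \cdot \mu' - \lambda \cdot \mu = \Theta(\beta') - \Theta(\beta)$, so $g_\xi$ preserves $\Phi$.

By (\ref{split}), the projection $\lambda: \hQ \rightarrow \A^5$ is smooth over $\A^5 \smallsetminus \{0\}$. Its fiber $\hQ_\lambda$ over $\lambda \neq 0$ is an affine bundle over the $\beta$-space $\A^6$, modeled on the hyperplane $\lambda^\perp \subset k^5$.

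\begin{lem} \label{submersion}
Let $(\lambda, \beta, \mu)$ be a point of $\hQ$ with $\lambda \neq 0$. Then $\xi \mapsto g_\xi(\lambda, \beta, \mu)$ is a smooth morphism from $\A^{40}$ to $\hQ_\lambda$.
\end{lem}

\begin{proof}
Varying the $\eta_i$ moves $\beta'$ in an arbitrary direction. Varying $M$ leaves $\beta'$ fixed and moves $\mu'$ by $M\lambda$, which is an arbitrary element of $\lambda^\perp$. So the differential is surjective at every point.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Under $\psi_0$, the coordinates of $\beta$ have degree $D = 2q^2$. The coordinate $\lambda_i$ has degree $d_i$, equal to $4q$ or $q(q+2)$, and $\mu_i$ has degree $2D - d_i$. Since $q \geq 3$, we have $d_i < D$. Choose the entries of $\eta_i$ to be forms in $P$ of degree $D - d_i$, and choose $M_{ij}$ to be a form of degree $2D - d_i - d_j$. These forty forms, all of positive degree, define a map $f: \A^{14} \rightarrow \A^{40}$. Set
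\[
\psi(z) = g_{f(z)} \, \psi_0(z).
\]
The formulas for $g_\xi$ show that the coordinates of $\psi$ are homogeneous of the same degrees as those of $\psi_0$. Since each $g_\xi$ is invertible and preserves $\Phi$, the map $\psi$ is admissible. Note that $\lambda \circ \psi = \lambda \circ \psi_0$; let $B \subset \P^{13}$ be the common zero locus of these five forms. We show that $X = X_\psi$ has the required properties when $f$ is general.

First, we claim that $X \smallsetminus B$ is empty or smooth of pure dimension nine. Let $Y$ be the complement of $B$ in a standard affine chart $\{z_w = 1\}$, and map $Y$ to $\A^5 \smallsetminus \{0\}$ by $\lambda \circ \psi_0$. Consider
\[
Y \times \A^{40} \longrightarrow Y \times_{\A^5} \hQ, \qquad (z, \xi) \mapsto (z, g_\xi \psi_0(z)).
\]
This is a morphism of smooth $Y$-schemes. It is smooth on each fiber, by Lemma~\ref{submersion}, and hence is smooth. By Proposition~\ref{smooth} and Lemma~\ref{projection}, the closed subscheme $Y \times_{\A^5} \hS$ of the target is smooth of pure codimension four. So the same is true of its preimage $\Sigma \subset Y \times \A^{40}$. The scheme $X \cap Y$ is the intersection of $\Sigma$ with the graph of $f$. The forms of any fixed positive degree separate first jets on $Y$, so the claim follows by applying Lemma~\ref{bertini} to each of the fourteen charts.

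Next, the cone over $X \cap B$ maps under the finite map $\psi$ into the fiber of $\lambda : \hS \rightarrow \A^5$ over $0$. By Lemma~\ref{projection},
\[
\dim (X \cap B) \leq 7.
\]
Thus $\dim X \leq 9$, and Proposition~\ref{ninefold} gives properties (1) and (2). It also shows that $X$ is connected and Cohen--Macaulay of pure dimension nine. The singular locus of $X$ lies in $X \cap B$, which has codimension at least two. By Serre's criterion $X$ is normal, and hence integral.

Finally, the condition $\dim X_2 \leq 5$ is open in $f$, by upper semicontinuity of fiber dimension for projective morphisms. It holds for $f = 0$, by Example~\ref{explicit}, so it holds for general $f$. Property (3) follows from Proposition~\ref{not stci}.
\end{proof}

\begin{remk} \label{singular}
The varieties just constructed are never smooth. Consider the $\P^3$ on which all of the variables $z_w$ of levels one and two vanish. Along this $\P^3$, the forms $s$, $\lambda \circ \psi_0$, and $\beta \circ \psi_0$ vanish to order at least two. By the formulas for $g_\xi$, so does $x \circ \psi$, and hence so do all nine generators of $IP$. The difficulty is that homogeneity only allows us to modify a coordinate by multiples of coordinates of no greater degree.
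\end{remk}

\subsection{Isolated singularities}

In the local setting there is no grading to respect, and the whole orthogonal group is available.

\begin{proof}[Proof of Theorem \ref{local}]
The group $\SO(\Phi)$ is split semisimple of dimension $120$. Its big Bruhat cell gives an open immersion $g : \Omega \rightarrow \SO(\Phi)$, where $\Omega$ is an open neighborhood of $0$ in $\A^{120}$.

Write $\<\ ,\ \>_\Phi$ for the polar form of $\Phi$. For $e, e' \in W$, the endomorphism
\[
\omega \mapsto \<\omega, e\>_\Phi \, e' - \<\omega, e'\>_\Phi \, e
\]
lies in the Lie algebra of $\SO(\Phi)$. Let $\omega$ be a nonzero point of $\hQ$, and let $e'$ be any vector in its tangent space $\omega^\perp$. If we choose $e$ with $\<\omega, e\>_\Phi = 1$, then this endomorphism takes $\omega$ to $e'$. Therefore every orbit map from $\SO(\Phi)$ to $\hQ \smallsetminus \{0\}$ is smooth. It follows that
\[
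(\A^{14} \smallsetminus \{0\}) \times \Omega \longrightarrow \hQ \smallsetminus \{0\}, \qquad (z, \xi) \mapsto g(\xi) \, \psi_0(z),
\]
is smooth. By Proposition~\ref{smooth}, the preimage $\Sigma$ of $\hS$ is smooth of pure codimension four.

The polynomials of degree at most two with no constant term separate first jets on $\A^{14} \smallsetminus \{0\}$. Indeed, near a point where $z_w \neq 0$, they include the products of the unit $z_w$ with all affine linear functions. Let $f$ be a general $120$-tuple of such polynomials, and define
\[
\psi(z) = g(f(z)) \, \psi_0(z)
\]
on the open neighborhood $f^{-1}(\Omega)$ of the origin. By Lemma~\ref{bertini}, $\psi^{-1}(\hS) \smallsetminus \{0\}$ is empty or smooth of pure dimension ten.

Since $\psi(0) = 0$, the map $\psi$ induces a homomorphism $A \rightarrow R$ that takes the coordinates into the maximal ideal, and $\mathfrak p = IR$ has height at least four. By Proposition~\ref{pullback}, $\mathfrak p$ has height four and nine minimal generators, and $R/\mathfrak p$ is Gorenstein of dimension ten. This local ring is regular away from its closed point. By Serre's criterion it is normal, so it is a domain and $\mathfrak p$ is prime.
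\end{proof}

\begin{thebibliography}{KPR02}

\bibitem[Bar70]{Barth70}
W.~Barth, \emph{Transplanting cohomology classes in complex-projective space}, Amer. J. Math. \textbf{92} (1970), 951--967.

\bibitem[BV24]{BenoistVoisin24}
O.~Benoist and C.~Voisin, \emph{On the smoothability problem with rational coefficients}, arXiv:2405.12620.

\bibitem[BE73]{BE73}
D.~Buchsbaum and D.~Eisenbud, \emph{What makes a complex exact?}, J. Algebra \textbf{25} (1973), 259--268.

\bibitem[ESS21]{ESS21}
D.~Erman, S.~Sam, and A.~Snowden, \emph{Strength and Hartshorne's conjecture in high degree}, Math. Z. \textbf{297} (2021), 1467--1471.

\bibitem[Fal81]{Faltings81}
G.~Faltings, \emph{Ein Kriterium f\"ur vollst\"andige Durchschnitte}, Invent. Math. \textbf{62} (1981), 393--401.

\bibitem[Ful98]{Fulton98}
W.~Fulton, \emph{Intersection theory}, second ed., Springer, 1998.

\bibitem[Har74]{Hartshorne74}
R.~Hartshorne, \emph{Varieties of small codimension in projective space}, Bull. Amer. Math. Soc. \textbf{80} (1974), 1017--1032.

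\bibitem[Kan88]{Kaneyama88}
T.~Kaneyama, \emph{Torus-equivariant vector bundles on projective spaces}, Nagoya Math. J. \textbf{111} (1988), 25--40.

\bibitem[Kle74]{Kleiman74}
S.~Kleiman, \emph{The transversality of a general translate}, Compositio Math. \textbf{28} (1974), 287--297.

\bibitem[Kum97]{Kumar97}
N.~Mohan Kumar, \emph{Construction of rank two vector bundles on $\P^4$ in positive characteristic}, Invent. Math. \textbf{130} (1997), 277--286.

\bibitem[KPR02]{KPR02}
N.~Mohan Kumar, C.~Peterson, and A.~P. Rao, \emph{Construction of low rank vector bundles on $\P^4$ and $\P^5$}, J. Algebraic Geom. \textbf{11} (2002), 203--217.

\bibitem[Mil80]{Milne80}
J.~Milne, \emph{\'Etale cohomology}, Princeton University Press, 1980.

\bibitem[Muk95]{Mukai95}
S.~Mukai, \emph{Curves and symmetric spaces, I}, Amer. J. Math. \textbf{117} (1995), 1627--1644.

\bibitem[Pay09]{Payne09}
S.~Payne, \emph{Toric vector bundles, branched covers of fans, and the resolution property}, J. Algebraic Geom. \textbf{18} (2009), 1--36.

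\bibitem[Ran83]{Ran83}
Z.~Ran, \emph{On projective varieties of codimension 2}, Invent. Math. \textbf{73} (1983), 333--336.

\bibitem[Rei15]{Reid15}
M.~Reid, \emph{Gorenstein in codimension 4: the general structure theory}, Adv. Stud. Pure Math. \textbf{65} (2015), 201--227.

\bibitem[SV00]{SV00}
T.~Springer and F.~Veldkamp, \emph{Octonions, Jordan algebras and exceptional groups}, Springer, 2000.

\bibitem[Sta20]{Stapleton20}
D.~Stapleton, \emph{A noncombinatorial proof that toric rank 2 bundles on projective space split}, arXiv:2001.11075.

\bibitem[Tan76]{Tango76}
H.~Tango, \emph{On morphisms from projective space $\P^n$ to the Grassmann variety $\mathrm{Gr}(n,d)$}, J. Math. Kyoto Univ. \textbf{16} (1976), 201--207.

\bibitem[Zak93]{Zak93}
F.~Zak, \emph{Tangents and secants of algebraic varieties}, Translations of Mathematical Monographs, vol. 127, American Mathematical Society, 1993.

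\end{thebibliography}

\end{document}
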